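\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\Hy{\mathbf H}
\def\cS{\mathcal S}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\CAT{\mathrm{CAT}(-1)}
\def\CPb{\overline{\PP}{}^2}
\def\reg{\mathrm{reg}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\St}{St}

\begin{document}
\title[The homeomorphism problem for projective surfaces]{Dehn fillings and the homeomorphism problem for smooth projective surfaces}
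\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two smooth complex projective surfaces are homeomorphic. The same holds for homotopy equivalence and for isomorphism of fundamental groups. In each complex dimension at least three it also holds for diffeomorphism. The fundamental groups in the proof are Dehn fillings of the groups of orbifolds supported on compact quotients of complex hyperbolic $4$--space.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{homeomorphism problem} for a class of compact manifolds asks for an algorithm that decides whether two members of the class are homeomorphic. Markov \cite{Markov} proved that there is no such algorithm for closed manifolds of any given dimension $d\geq4$. His proof turns an arbitrary finite presentation into a manifold. For simply connected manifolds of dimension at least five the problem is solvable, by Nabutovsky--Weinberger \cite{NW}.

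A complex projective variety defined over $\overline\Q$ is described by finitely many equations, so the same problem can be posed for varieties. It is solvable for smooth curves. It is also solvable for simply connected smooth surfaces, by Freedman's classification \cite{FQ}. If singularities are allowed, then every finitely presented group is the fundamental group of an irreducible projective variety, by Simpson \cite{Simpson}; see also Kapovich--Koll\'ar \cite{KK}. In particular, isomorphism of fundamental groups is undecidable for singular varieties.

The smooth case is different. The fundamental group of a smooth projective variety is a \emph{K\"ahler group}, and such groups are heavily restricted \cite{ABCKT}. For example, they are never nontrivial free products, which rules out the connected sums on which Markov's argument depends. To our knowledge the homeomorphism problem for smooth projective varieties has remained open in every dimension $n\geq2$. Our main result settles it.

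Fix a finitely presented group $G_0$ with unsolvable word problem. Throughout, $w$ is a word in its generators, and ``$w=1$'' refers to equality in $G_0$.

\begin{theorem}\label{thm:main}
There is an algorithm which, given $w$, produces equations over $\overline\Q$ for two smooth connected projective surfaces $X_w$ and $X'_w$ with the following properties.
\begin{enumerate}
\item If $w=1$, then $X_w$ and $X'_w$ are homeomorphic, and $X_w\times\PP^k$ and $X'_w\times\PP^k$ are diffeomorphic for all $k\geq1$.
\item If $w\neq1$, then $\pi_1(X'_w)$ has an element of order $3$ and $\pi_1(X_w)$ has none.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $n\geq2$. For smooth complex projective varieties of dimension $n$, given by equations over $\overline\Q$, each of the following relations is undecidable:
\begin{enumerate}
\item homeomorphism;
\item homotopy equivalence;
\item isomorphism of fundamental groups;
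\item diffeomorphism, provided that $n\geq3$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, each relation holds between $X_w\times\PP^{n-2}$ and $X'_w\times\PP^{n-2}$ if and only if $w=1$.
\end{proof}

Our starting point is an idea of Bregman--Groves--Zhu \cite{BGZ}. They perform a Dehn filling of a complex hyperbolic lattice which is geometrically a compactification. The filled group is then K\"ahler, while the theory of long fillings \cite{Osin,GrovesManning} carries information over from the unfilled group. They use this to obstruct actions on cube complexes. We use it to construct K\"ahler groups. Our fillings correspond to blowing up points at which four totally geodesic divisors meet, and the information carried over is an instance of the word problem. The outcome is the following.

\begin{theorem}\label{thm:threefold}
There is an algorithm which, given $w$, produces an irreducible projective threefold $T$ over $\overline\Q$, all of whose singularities are isolated of type $\C^3/\pm1$, and a singular point $y\in T$, with the following properties. Let $K=\pi_1(T^{\reg})$, and let $t\in K$ be the image of the generator of the local fundamental group at $y$.
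\begin{enumerate}
\item The group $K/\ncl{t}$ has no element of order $3$.
\item If $w=1$, then $t=1$.
\item If $w\neq1$, then $K$ has an element of order $3$.
\end{enumerate}
\end{theorem}

We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:threefold} in Section~\ref{sec:surfaces}, by comparing a hypersurface section of $T$ through $y$ with one that misses $y$.

Several other ideas come from earlier work. Our presentations by commuting involutions are variants of Slofstra's solution groups \cite{Slofstra1}, and the device in Step~2 of Proposition~\ref{prop:system} is his \cite{Slofstra2}. Panov--Petrunin \cite{PP} obtained arbitrary finitely presented groups by killing torsion in real hyperbolic orbifold groups. Hu--Wu \cite{HuWu} recently used totally geodesic divisors in arithmetic quotients to produce projective surfaces with infinite fundamental group and trivial profinite completion. The passage from an orbifold to a variety is a standard extension of Serre's construction \cite{Serre,Kollar}. The last step combines Norman's trick \cite{Norman} with an observation of Gompf \cite{Gompf} about spheres of square $-4$.

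As an application, finite covers cannot detect the difference between our surfaces in general.

\begin{corollary}
For some $w\neq1$, the non-isomorphic groups $\pi_1(X_w)$ and $\pi_1(X'_w)$ have the same finite quotients.
\end{corollary}

\begin{proof}
Otherwise we could certify that $w\neq1$ by searching for a finite group which is a quotient of exactly one of them. Since $w=1$ can always be certified, this would solve the word problem in $G_0$.
\end{proof}

\noindent\textbf{Outline:} Section~\ref{sec:review} introduces systems of involutions and recalls what we need about Dehn fillings. In Section~\ref{sec:encode} we encode $w$ in a configuration of round balls in $\R^3$. In Section~\ref{sec:fill} we place the configuration in a complex hyperbolic manifold and prove Theorem~\ref{thm:threefold}. Section~\ref{sec:surfaces} contains the proof of Theorem~\ref{thm:main}.

\section{Systems of involutions and their fillings}\label{sec:review}

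In this section we fix terminology and collect two results on groups acting on hyperbolic spaces.

\begin{definition}
A \emph{system} $\cS$ is a finite set of \emph{variables}, covered by a collection of four-element subsets called \emph{blocks}, some of which are declared \emph{full}. Let $W(\cS)$ be the right-angled Coxeter group generated by the variables, in which two variables are required to commute when they lie in a common block. For a block $\beta$, let $t_\beta$ be the product of its variables. We set
\[
N(\cS)=\ncl{t_\beta : \beta\text{ full}}\unlhd W(\cS),\qquad G(\cS)=W(\cS)/N(\cS).
\]
The system is \emph{independent} if any three variables of a block are linearly independent in the $\F_2$--vector space $G(\cS)^{\rm ab}$.
\end{definition}

\begin{definition}\label{def:encode}
Let $\cS$ be a system with a \emph{marked} block $\beta_0$ which is not full. Put $t=t_{\beta_0}$, and let $\cS^+$ be the system obtained by declaring $\beta_0$ full. We say that $\cS$ \emph{encodes} $w$ if
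\begin{enumerate}
\item $\cS^+$ is independent (hence so is $\cS$), and $G(\cS^+)$ has no element of order $3$;
\item if $w=1$, then $t=1$ in $G(\cS)$;
\item if $w\neq1$, then $G(\cS)$ has an element of order $3$.
\end{enumerate}
\end{definition}

\subsection{Dehn fillings}
Given a subgroup $W\leq\Lambda$ and $N\unlhd W$, the corresponding \emph{Dehn filling} of $\Lambda$ is $\Lambda/\ncl N$. We need a criterion for a filling to be long whose constants do not depend on $\Lambda$. We use the rotating families of Dahmani--Guirardel--Osin \cite{DGO}.

\begin{definition}
Let $\Lambda$ act by isometries on a $\delta$--hyperbolic geodesic space. A \emph{rotating family} is an invariant set of points, called \emph{apices}, together with a subgroup $R_c$ fixing each apex $c$, such that $R_{gc}=gR_cg^{-1}$ for $g\in\Lambda$. It is \emph{$\rho$--separated} if distinct apices are at distance at least $\rho$. It is \emph{very rotating} if, whenever $1\neq g\in R_c$ and
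\[
d(x,c),\,d(x',c)\in[20\delta,40\delta],\qquad d(gx,x')\leq15\delta,
\]
every geodesic from $x$ to $x'$ contains $c$.
\end{definition}

\begin{theorem}[Theorem 5.3 and Proposition 5.29 of \cite{DGO}]\label{thm:DGO}
For each $\delta>0$ there is $\rho\geq200\delta$ such that the following holds for every $\rho$--separated very rotating family. Let $R$ be the subgroup generated by the groups $R_c$. Then
\begin{enumerate}
\item $R\cap\operatorname{Stab}(c)=R_c$ for each apex $c$;
\item every element of finite order of $\Lambda/R$ has a preimage in $\Lambda$ with bounded orbits.
\end{enumerate}
\end{theorem}

For (1), the cited theorem says that an element of $R$ is loxodromic or lies in some $R_{c'}$, and the very rotating condition prevents a nontrivial element of $R_{c'}$ from fixing another apex.

\begin{lemma}\label{lem:collapse}
There is a universal constant $\delta\geq1$ with the following property. Let $\Lambda$ act properly and cocompactly on a proper $\CAT$ space. Let $Z$ be a closed $2$--quasi-convex subset on which its stabilizer acts cocompactly, and whose distinct translates are at distance at least $1$. Then the space obtained by collapsing each translate of $Z$ to a point is geodesic and $\delta$--hyperbolic.
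\end{lemma}

\begin{proof}
The distances between translates of $Z$ are attained and form a closed discrete subset of $\R$. Hence the infimum defining the quotient metric is attained. The quotient is uniformly quasi-isometric to the electrification of the space along the translates of $Z$. This is hyperbolic, with a constant depending only on the hyperbolicity and quasi-convexity constants \cite[Proposition 2.10]{DM}.
\end{proof}

From now on $\delta$ and $\rho$ are fixed integers as in Lemma~\ref{lem:collapse} and Theorem~\ref{thm:DGO}. Our algorithms use these and finitely many other fixed data which do not depend on $w$.

\section{Encoding a word: involutions and round balls}\label{sec:encode}

In this section we encode $w$ in a system, and then arrange that the variables are balls in $\R^3$ with commutation given by orthogonality.

\subsection{An algebraic encoding}
By a \emph{triple relation} we mean a relation $abc=1$ among three distinct generators, each of which is required to have square $1$. It implies that $a,b,c$ commute.

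\begin{proposition}\label{prop:system}
There is an algorithm which, given $w$, produces a system encoding $w$.
\end{proposition}

\begin{proof}
\emph{Step 1: a quotient of a Steinberg group.} Let $F$ be the free associative $\F_2$--algebra on the generators of $G_0$, symbols for their inverses, and two more letters $u,v$. Let $I_w$ be the ideal generated by a fixed finite set of relations for $\F_2[G_0]$, together with $u(w-1)v-1$. If $w=1$, then $I_w=F$. If $w\neq1$, then $w-1$ has infinite rank on the direct sum of countably many copies of $\F_2[G_0]$. So there are linear endomorphisms $u,v$ of this space with $u(w-1)v=1$, and $I_w\neq F$.

The Steinberg group $\St_5(F)$ has generators $x_{ij}(a)$, for $a\in F$ and $1\leq i\neq j\leq5$, and relations
\begin{gather*}
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{kl}(b)]=1\quad(j\neq k,\ i\neq l),\\
[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\neq k).
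\end{gather*}
Each generator has square $1$. Let $H$ be the quotient of $\St_5(F)$ by the elements $x_{12}(r)$, where $r$ runs over the given generators of $I_w$. Put $\tau=x_{12}(1)$. In any quotient of $\St_5(F)$, the commutator relations show that $\{a: x_{12}(a)=1\}$ is an ideal, and that it does not change if $12$ is replaced by $ij$. Thus $\tau$ normally generates $H$, and $H=1$ if $w=1$. If $w\neq1$, then $x_{12}(1)x_{21}(1)$ has order $3$ in $H$. Indeed, its cube is trivial in $\St_5(\F_2)=\mathrm{SL}_5(\F_2)$ \cite{Steinberg}, and its image in $\mathrm{GL}_5(F/I_w)$ is nontrivial.

We need a finite presentation of $H$ of a special form. Call a finite set $\cA\subset F\setminus\{0\}$ \emph{closed} if it contains $1$ and the letters, each of its non-monomials is a sum of two of its elements with fewer terms, and each of its monomials of length at least two is a product of two shorter monomials in $\cA$. Let $H(\cA)$ have generators $x_{ij}(a)$ with $a\in\cA$, subject to $x_{ij}(a)^2=1$ and to the Steinberg relations among these generators. Each $H(\cA)$ is generated by the $x_{ij}(a)$ with $a$ equal to $1$ or a letter. So these groups form a direct system of surjections, with limit $\St_5(F)$. By Krsti\'c--McCool \cite{KM}, $\St_n$ of a finitely presented ring is finitely presented for $n\geq4$. Hence there is a fixed $\cA_0$ such that $H(\cA)=\St_5(F)$ for all closed $\cA\supset\cA_0$. We take $\cA$ to contain the generators of $I_w$.

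Each nontrivial commutator relation has the form $(xy)^2=c$, where $c$ commutes with $y$. We replace it by a new generator $z$ of square $1$, the triple relation $ycz=1$, and the \emph{conjugation relation} $xyx=z$. To express a relation $g=1$, we add generators $z_1,\dots,z_4$ of square $1$ with all four triple relations among them. This forces each $z_i$ to be trivial, and we impose $gz_1z_2=1$. We have computed a presentation of $H$ by generators of square $1$, commutations, triple relations, and conjugation relations $xyx=z$ in which $y$ and $z$ commute.

\emph{Step 2: removing the conjugation relations.} Following Slofstra \cite{Slofstra2}, replace each conjugation relation by seven new generators $u_1,\dots,u_7$ of square $1$ and the triple relations
\begin{equation}\label{eq:gadget}
xu_1u_2=yu_2u_3=u_3u_4u_5=xu_5u_6=zu_6u_7=u_1u_4u_7=1.
\end{equation}
Call the resulting group $H^\sharp$. The first five relations give $u_7=zxyx\,u_1u_4$, so the last gives $z=xyx$. Thus there is a homomorphism $H\to H^\sharp$.

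This homomorphism is injective. Embed $H$ diagonally in $(H\times H)\rtimes\langle\sigma\rangle$, where $\sigma$ is an involution exchanging the factors, and send $u_1,\dots,u_7$ to
\[
x\sigma,\quad\sigma,\quad y\sigma,\quad(yx,xy)\sigma,\quad(yxy,x),\quad(xyxy,1),\quad(y,z).
\]
These elements satisfy \eqref{eq:gadget}. They have square $1$, because $(xy)^4=(zy)^2=1$. So the diagonal embedding factors through $H^\sharp$.

If we kill $\tau$, then all generators of $H$ die, and \eqref{eq:gadget} becomes
\[
u_1=u_2=u_3,\qquad u_5=u_6=u_7,\qquad u_1u_4u_5=1.
\]
Hence $H^\sharp/\ncl\tau$ is a free product of Klein four-groups.

\emph{Step 3: making the system independent.} For each generator $a$ of $H^\sharp$, take variables $A_a,P_a,P_a^1,P_a^2,P_a^3$ and a full block $\{P_a,P_a^1,P_a^2,P_a^3\}$. For each triple relation $abc=1$, take a new variable $S$ and two full blocks
\[
\{A_a,A_b,A_c,S\},\qquad\{P_a,P_b,P_c,S\}.
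\]
The marked block is $\{A_\tau,P^1_\tau,P^2_\tau,P^3_\tau\}$. We also require each $P^i_a$ to commute with all other variables introduced so far, and $A_a$ to commute with $A_b$ whenever $[a,b]=1$ is one of the relations. We impose each of these commutations by a block which is not full, consisting of the two variables and two fresh ones. This defines $\cS$.

Let $E$ be the elementary abelian $2$--group with basis the $P_a^i$. Before the fresh variables are added, the group presented is $H^\sharp\times E$, where $a=A_aP_a$. In particular $t=\tau$. Consider the projection to $E$, which kills $t$. It sends both $A_a$ and $P_a$ to $P_a^1P_a^2P_a^3$. Any three variables of one of the blocks without fresh variables have independent images, and so do the two variables of each imposed commutation. Sending the fresh variables to additional basis elements shows that $\cS^+$ is independent.

It also follows that $G(\cS)$ is obtained from $H^\sharp\times E$ by amalgamating copies of $(\Z/2)^4$ over Klein four-subgroups. The group $G(\cS^+)$ is obtained in the same way from $(H^\sharp/\ncl\tau)\times E$. An element of finite order in an amalgam is conjugate into a factor, so $G(\cS^+)$ has no element of order $3$. Conditions (2) and (3) of Definition~\ref{def:encode} follow from Steps 1 and 2.
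\end{proof}

\subsection{A geometric encoding}
Model real hyperbolic space $\Hy^4_\R$ on the quadratic form $x_1^2+\dots+x_4^2-\sqrt2\,x_5^2$, and identify its boundary with $\R^3\cup\{\infty\}$. A round ball in $\R^3$ is then the ideal boundary of a half-space. We call the ball \emph{rational} if this half-space has a normal vector in $\Z[\sqrt2]^5$.

\begin{definition}
A system is \emph{geometric} if its variables are rational closed balls in $\R^3$, two of them have orthogonal boundaries if they share a block and are disjoint otherwise, and every set of pairwise orthogonal variables lies in a block.
\end{definition}

\begin{proposition}\label{prop:balls}
There is an algorithm which, given $w$, produces a geometric system encoding $w$.
\end{proposition}

\begin{proof}
A \emph{link} between two disjoint balls $x,x'$ is a triple of mutually orthogonal balls which are orthogonal to both. The normal vectors of $x,x'$ span a plane of signature $(1,1)$, and a link corresponds to an orthogonal frame in the complement of this plane. So links persist when $x$ and $x'$ are perturbed. A \emph{wire} is a sequence of balls $x_0,\dots,x_l$ with a link between each consecutive pair, such that any two of these balls are disjoint unless the definition of a link requires them to be orthogonal.

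There is a \emph{straight} infinite wire, in which all balls have radius $1/\sqrt2$. Two such balls are orthogonal when their centers are at distance $1$, and disjoint when the distance exceeds $\sqrt2$. Put $d=\sqrt{8/3}$ and center $x_i$ at $(0,0,id)$. Center the $i$th link at the vertices of any horizontal equilateral triangle of side $1$ with barycenter $(0,0,(i-\frac12)d)$. The required distances equal $1$, and all others are at least $d>\sqrt2$.

Since the last inequality is strict, wires are flexible. Along a smooth embedded arc, place balls whose radii are $\sqrt3/4$ times the spacing of their centers. If the spacings are small and consecutive spacings have ratio close to $1$, then short stretches of the sequence are close to the straight wire, up to similarity. They can therefore be linked to form a wire, lying close to the arc.

A wire can also be attached at any point $q$ of the boundary of a given ball. By a similarity, assume that the ball is $x_0$ and that $q$ is its north pole. The other balls of the straight wire $x_0,x_1,\dots$ avoid a neighborhood of the south pole. Apply a high power of the M\"obius dilation which preserves $x_0$ and moves points from the south pole towards the north pole. This carries all the other balls into an arbitrarily small neighborhood of $q$. The images of the $x_i$ run outwards along the axis, their radii tend to zero, and their short stretches converge to those of the straight wire, up to similarity. We may thus truncate far out and continue along an arc as in the previous paragraph. Doing this at both ends and interpolating the spacing slowly, we obtain the following: given two disjoint balls and an embedded arc joining them in their complement, straight and normal to the spheres near its ends, there is a wire between the balls whose other members lie in any prescribed neighborhood of the arc.

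Now let $\cS$ be given by Proposition~\ref{prop:system}. For each block choose four mutually orthogonal balls, labeled by its variables, with different blocks far apart. Join the balls carrying each given label in a row, using wires along disjoint arcs. We can perturb all balls to be rational. To do so, first perturb the original blocks and the balls $x_i$, and then the links, using Gram--Schmidt over $\Q(\sqrt2)$ to preserve orthogonality.

Let $\cS'$ have all these balls as variables. Its blocks are the original ones, with their original status, together with two full blocks $\{x,a,b,c\}$ and $\{x',a,b,c\}$ for each link $a,b,c$ between $x$ and $x'$. This system is geometric. The two blocks of a link impose $x=abc=x'$. Hence $G(\cS')$ is obtained from $G(\cS)$ by amalgamating one copy of $(\Z/2)^3$ over a subgroup of order two for each link, and similarly for $G(\cS'^+)$. In the abelianization $a$ and $b$ are new basis elements, so independence is preserved. Thus $\cS'$ encodes $w$. Finally, a rational configuration of this kind can be recognized by finitely many computations in $\Q(\sqrt2)$, so we can find one by enumeration.
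\end{proof}

\section{Dehn fillings: complex hyperbolic orbifolds}\label{sec:fill}

In this section we prove Theorem~\ref{thm:threefold}. Let $\cS$ be a geometric system and write $W=W(\cS)$.

Let $B=\Hy^4_\C$ be defined by the Hermitian form $|z_1|^2+\dots+|z_4|^2-\sqrt2\,|z_5|^2$, with curvature in $[-4,-1]$. The normal vector $v_j\in\Z[\sqrt2]^5$ of the $j$th variable defines a complex hyperplane $H_j\subset B$, which we call a \emph{mirror}. Two mirrors are orthogonal if their variables share a block, and otherwise have disjoint closures. The four mirrors of a block meet in a single point, its \emph{corner}.

Choose an algebraic point $o\in\Hy^4_\R$ outside all the half-spaces, and identify $B$ with the unit ball in $\C^4$ so that $o=0$ and $\Hy^4_\R=B\cap\R^4$. The $j$th half-space is $\{\ell_j\geq1\}$ for a real linear form $\ell_j$, and $H_j=\{\ell_j=1\}$. Write $B_s$ for the closed metric ball of radius $s$ about $o$, and put $B_\infty=B$. Choose an integer $r_0$ such that all corners lie in the interior of $B_{r_0}$.

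We shall give complex hyperbolic manifolds an orbifold structure of order two along totally geodesic divisors that meet orthogonally. Such an orbifold is locally modeled on iterated double covers of $B$, branched along mutually orthogonal hyperplanes. With the pulled-back path metric, these models are $\CAT$; see \cite[\S4.4]{Gromov} and \cite{Allcock,ACT}. By the Cartan--Hadamard theorem \cite[III.$\mathcal G$.2.15]{BH}, a complete orbifold of this kind is developable and its universal cover is $\CAT$.

\subsection{The local model}
Give $B$ an orbifold structure of order two along the mirrors.

\begin{lemma}\label{lem:pi1}
For $r_0\leq s\leq\infty$, the orbifold fundamental group of $B_s$ is $W$. The variables are meridians of the mirrors, and those of a block are the standard generators of the local group at its corner.
\end{lemma}

\begin{proof}
Consider the real hypersurfaces $M_j=\{z\in B_s:\ell_j(z)\in[1,\infty)\}$. Their complement is star-shaped about $o$. A corner lies in no half-space other than those of its block, since five variables cannot be pairwise orthogonal. So near a corner on $H_j$ there is a real point $q_j\in H_j$ with $\ell_k(q_j)<1$ for all $k\neq j$. The set $M_j\setminus\bigcup_{k\neq j}M_k$ is star-shaped about $q_j$.

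By general position, the fundamental group of the complement of the mirrors has one generator for each $M_j$, and one commutation relation for each pair with $M_j\cap M_k\neq\emptyset$. If $z\in M_j\cap M_k$, then $\operatorname{Re}z$ lies in both half-spaces, so the two variables share a block. Conversely, if they share a block, then $M_j$ and $M_k$ cross near its corner. Killing the squares of the generators gives $W$. Finally, the segment from $o$ to a corner meets no $M_j$ before its endpoint, and a small meridian of $H_j$ near that corner crosses only $M_j$.
\end{proof}

Let $\pi\colon X_0\to B$ be the universal orbifold cover, and put $Z_s=\pi^{-1}(B_s)$. Call a metric ball in $B$ \emph{standard} if it meets at most three mirrors, and its center lies on all of those it meets.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item For each integer $L\geq1$ one can compute $r(L)$ such that every ball of radius $L$ with center outside $B_{r(L)}$ is contained in a standard ball.
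\item One can compute $r_2$ such that $Z_s$ is $2$--quasi-convex in $X_0$ for all $s\geq r_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $L_i=8^iL$ for $0\leq i\leq4$. The set of points within $L_4$ of two disjoint mirrors, or of all four mirrors of a block, is bounded. Choose $r(L)$ so that $B_{r(L)}$ contains it. Such a radius can be found using the decision procedure for real closed fields.

For $x\notin B_{r(L)}$, let $\sigma_i$ be the set of mirrors within $L_i$ of $x$. These sets increase, and each consists of at most three pairwise orthogonal mirrors. So $\sigma_i=\sigma_{i+1}$ for some $i\leq3$. Projection to a mirror is $1$--Lipschitz and preserves the mirrors orthogonal to it. Projecting successively, we find a point $x'$ on all mirrors of $\sigma_i$ with $d(x,x')\leq3L_i$. The ball of radius $4L_i$ about $x'$ contains $B(x,L_i)$ and lies in $B(x,L_{i+1})$, so it is standard.

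(2) Put $L=2r_0+3$ and $r_1=\max\{r_0,r(L)\}$. We claim that $Z_{r_1}$ is $L$--quasi-convex. Let $f=d(o,\pi(\cdot))$. Suppose that on some geodesic with endpoints in $Z_{r_1}$, the maximum of $f$ is attained at a point $x$ with $f(x)>r_1+L$. Then $x$ is the midpoint of a subsegment of length $2L$. The set $\sigma$ of mirrors meeting $B(\pi(x),L)$ is contained in a block. Let $p$ be the corner of this block, and let $X_\sigma$ be the $(\Z/2)^\sigma$--cover of $B$ branched along $\sigma$ only.

The natural map $X_0\to X_\sigma$ is a local isometry over $B(\pi(x),L)$, so it takes our subsegment to a geodesic. The point $p$ has a single preimage in $X_\sigma$, and distance from that preimage is distance from $p$ in $B$. By the $\CAT$ inequality, one endpoint of the subsegment is farther from $p$ than $x$ is, by at least $L-2$. At that endpoint $f\geq f(x)+L-2-2r_0>f(x)$. This contradiction proves the claim.

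For $s\geq r_2:=r_1+L$, the set $Z_s$ is a neighborhood of $Z_{r_1}$ of radius at least $L$. Triangles in $X_0$ are $1$--slim, so $Z_s$ is $2$--quasi-convex.
\end{proof}

\subsection{The lattice and its fillings}
From now on put
\[
r=\max\{r_2,r(100\delta)\},\qquad s=r+\rho.
\]
Let $\Gamma(q)$ be the principal congruence subgroup of level $q$ in the unitary group of our Hermitian form over $\Z[\sqrt2,i]$. The conjugate form, with $\sqrt2$ replaced by $-\sqrt2$, is definite. So for $q\geq3$ the group $\Gamma(q)$ acts freely and cocompactly on $B$.

\begin{lemma}\label{lem:level}
One can compute a multiple $q$ of $3$ such that $\Gamma=\Gamma(q)$ has the following properties.
\begin{enumerate}
\item The translates of $B_{s+3}$ are pairwise disjoint.
\item If $\gamma H_j$ meets $B_{s+3}$, then $\gamma H_j=H_j$.
\item If $\gamma H_j$ meets $H_k$, then either $j=k$ and $\gamma H_j=H_j$, or $j\neq k$ and they are orthogonal.
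\end{enumerate}
\end{lemma}

\begin{proof}
An element of $q\Z[\sqrt2,i]$ vanishes if all its conjugates have modulus less than $q$. At the definite place all quantities below are automatically bounded. If $\gamma B_{s+3}$ meets $B_{s+3}$, then the entries of $\gamma$ are explicitly bounded at the other place too, so $\gamma=1$ for large $q$. In the same way, the hypothesis of (2) bounds $\gamma v_j$, and so $\gamma v_j=v_j$.

In (3), the vectors $\gamma v_j$ and $v_k$ span a positive definite subspace, so $|\langle\gamma v_j,v_k\rangle|\leq|v_j||v_k|$. For large $q$ this forces $\langle\gamma v_j,v_k\rangle=\langle v_j,v_k\rangle$. If $j=k$, we get $\gamma v_j=v_j$. If $j\neq k$, then $H_j$ and $H_k$ cannot have disjoint closures, so the inner product is zero.
\end{proof}

The quotient $Y=\Gamma\backslash B$ is a smooth projective fourfold. The images $D_j$ of the mirrors are smooth divisors which cross orthogonally. Let $\cO$ be the orbifold with underlying space $Y$ and order two along each $D_j$. Let $\Lambda$ be its fundamental group and $\widetilde\cO$ its universal cover. By Lemmas~\ref{lem:pi1} and~\ref{lem:level}, there is a homomorphism $W\to\Lambda$. Define
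\[
K(\cS)=\Lambda/\ncl{N(\cS)}.
\]
Note that $\Lambda$ does not depend on which blocks are full.

\begin{proposition}\label{prop:fill}
If $\cS$ is independent, then $G(\cS)\to K(\cS)$ is injective, and every element of order $3$ in $K(\cS)$ is conjugate into $G(\cS)$.
\end{proposition}

\begin{proof}
The inclusion of $B_{s+3}$ in $\cO$ lifts to a $W$--equivariant local isometry from the interior of $Z_{s+3}$ to $\widetilde\cO$. A geodesic of $X_0$ with endpoints in $Z_s$ stays in $Z_{s+2}$. It therefore maps to a local geodesic of $\widetilde\cO$, which is a geodesic. Thus $Z_s$ embeds isometrically and $W$ injects into $\Lambda$. The image of $Z_s$ is a component of the preimage of $B_s\subset Y$, and its stabilizer is $W$. Hence $Z=Z_r$ is $2$--quasi-convex in $\widetilde\cO$, has stabilizer $W$, and its distinct translates are at distance at least $2\rho$.

Collapse the translates of $Z$ as in Lemma~\ref{lem:collapse}. Let $c$ be the image of $Z$, and put $R_{gc}=gN(\cS)g^{-1}$. This is a $\rho$--separated rotating family. We show that it is very rotating.

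Let $g\in N(\cS)$, and let $x,x'$ be at distance between $20\delta$ and $40\delta$ from $c$, with $d(gx,x')\leq15\delta$. Suppose that some geodesic from $x$ to $x'$ avoids $c$. It has length at most $80\delta$, and a geodesic from $x'$ to $gx$ avoids $c$ as well. We obtain a path from $x$ to $gx$ of length at most $95\delta$ which lies in $Z_s\setminus Z\subset X_0$. By the choice of $r$, its projection to $B$ lies in a standard ball $U$. So $g$ stabilizes a component of $\pi^{-1}(U)$. That stabilizer is generated by at most three commuting involutions, conjugate to distinct variables of a block. By independence it injects into $G(\cS)^{\rm ab}$. Hence $g=1$, as required.

Theorem~\ref{thm:DGO}(1) now gives $\ncl{N(\cS)}\cap W=N(\cS)$, which is the first assertion. Let $k\in K(\cS)$ have order $3$. By Theorem~\ref{thm:DGO}(2), it has a preimage $g$ with bounded orbits in the collapsed space. By hyperbolicity, some point $x$ has a $\langle g\rangle$--orbit of diameter at most $10\delta$. If $x$ is within $20\delta$ of an apex, then $g$ moves that apex by at most $50\delta<\rho$, and so fixes it. In this case $k$ is conjugate into $G(\cS)$. Otherwise geodesics between points of the orbit avoid all apices, so the orbit is bounded in $\widetilde\cO$. Then $g$ fixes a point of $\widetilde\cO$. Point stabilizers are elementary abelian $2$--groups, so $k^2=1$, which is absurd.
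\end{proof}

\subsection{Proof of Theorem~\ref{thm:threefold}}
We use the Lefschetz theorem in the following form \cite[Part II, \S5.1]{GM}. If $U\subset\PP^N$ is a smooth connected quasi-projective variety of dimension at least three, then a general hyperplane section of $U$ is connected and has the same fundamental group as $U$.

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
Let $\cS$ be a geometric system encoding $w$, given by Proposition~\ref{prop:balls}. Put $K=K(\cS)$, so that $K/\ncl t=K(\cS^+)$. Applying Proposition~\ref{prop:fill} to $\cS$ and to $\cS^+$ shows that the pair $(K,t)$ has the three required properties. It remains to realize this pair by a threefold.

Let $Y_1$ be the blow-up of $Y$ at the corners of the full blocks and of the marked block. By Lemma~\ref{lem:pi1}, the meridian of the exceptional divisor over the corner of $\beta$ is $t_\beta$. Give $Y_1$ the orbifold structure of order two along the strict transforms of the $D_j$ and along the exceptional divisor $E_0$ over the marked corner. The other exceptional divisors carry no orbifold structure, so their meridians die. The fundamental group of this orbifold is therefore $K$, and the meridian of $E_0$ is $t$.

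Each orbifold divisor $D$ has a square root $\mathcal L_D$ as an orbifold line bundle. Let $P_D\to Y_1$ be the variety underlying the projectivization of the sum of three trivial line bundles and $b$ copies of $\mathcal L_D$. Here $b=2$ if $D=E_0$, and $b=3$ otherwise. Over an open set $U$ where $D=\{f=0\}$, this variety is
\[
\bigl(\{(p,u)\in U\times\C:u^2=f(p)\}\times\PP^{2+b}\bigr)/\iota,
\]
where $\iota$ changes the signs of $u$ and of the last $b$ homogeneous coordinates. Invariants of degree two in the homogeneous coordinates embed $P_D$ in a projective bundle over $Y_1$, so $P_D$ is projective. The fixed locus of $\iota$ has two parts, of codimensions $4$ and $1+b$.

Let $P$ be the fiber product over $Y_1$ of all the $P_D$. Since the divisors have normal crossings, $P$ underlies an orbifold bundle over $Y_1$ whose fiber is a product of projective spaces. Its points with nontrivial stabilizer form the singular locus of $P$, which has codimension three. Hence $\pi_1(P^{\reg})=K$. The codimension three part of the singular locus lies over $E_0$. At a general point of it, $P$ is locally the product of a manifold with $\C^3/\pm1$, and the local fundamental group is generated by $t$. A general three-dimensional linear section $T$ of $P$ therefore has a nonempty finite set of singular points, all of type $\C^3/\pm1$ and with local generator conjugate to $t$. By the Lefschetz theorem, $\pi_1(T^{\reg})=K$.

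We may take $T$ and a singular point $y$ to be defined over $\overline\Q$. Indeed, $(T,y)$ is a fiber of a family defined over $\overline\Q$. After shrinking the base, this family is topologically locally trivial with constant singularity type, and the base has $\overline\Q$--points.

Finally we explain how to find equations. Fix once and for all a semialgebraic Dirichlet domain for $\Gamma(3)$, with its face pairings. The pair $(Y,\bigcup D_j)$ is obtained by gluing finitely many copies of this domain. Effective semialgebraic triangulation \cite{BPR} then yields a finite presentation of $K$ and a word representing $t$. Now enumerate all irreducible projective threefolds $T'$ over $\overline\Q$ with only singularities of type $\C^3/\pm1$, together with a singular point. This type is recognizable: blowing up the point gives a smooth variety with exceptional divisor $\PP^2$ of normal degree $-2$. For each $T'$, triangulation gives a presentation of $\pi_1(T'^{\reg})$ and a word for the local generator. Search in parallel for an isomorphism with $K$ taking this word to $t$. An isomorphism of finitely presented groups has a finite certificate, and we have shown that a suitable $T'$ exists. So the search terminates.
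\end{proof}

\section{The homeomorphism problem: surfaces}\label{sec:surfaces}

In this section we prove Theorem~\ref{thm:main}. We write $\PP^2$ for the complex projective plane and $\CPb$ for the same manifold with the opposite orientation.

\subsection{Rational blow-downs}
Let $\Sigma$ be a smoothly embedded sphere of square $-4$ in a closed connected oriented smooth $4$--manifold $V$. Let $Q$ be the complement of an open tubular neighborhood of a smooth conic in $\PP^2$. The \emph{rational blow-down} of $\Sigma$ is obtained by replacing a tubular neighborhood $\nu(\Sigma)$ with $Q$. It does not depend on the identification of the boundaries \cite{FS}. Let $M$ be the Milnor fiber of $x^2+y^3+z^7$.

\begin{lemma}\label{lem:blowdown}
Suppose that the meridian of $\Sigma$ is null-homotopic in $V\setminus\Sigma$, and that $V\setminus\Sigma$ contains a copy of $M$. Let $S$ be the rational blow-down of $\Sigma$. Then $X=V\#\CPb$ and $X'=S\#2\CPb$ are homeomorphic. Moreover, $X\times\PP^k$ and $X'\times\PP^k$ are diffeomorphic for $k\geq1$.
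\end{lemma}

\begin{proof}
The manifold $M$ is simply connected, its boundary is a homology sphere, and its intersection form is even of signature $(2,10)$. By Freedman's classification for such manifolds \cite{FQ,Boyer}, it has a topological connected summand $S^2\times S^2$. Thus $X\setminus\Sigma$ has a topological connected summand $(S^2\times S^2)\#\CPb$. We work in the topological category, using the immersion and normal bundle theorems of \cite[Chapters 8 and 9]{FQ}.

Cap off a small meridian disk of $\Sigma$ with a null-homotopy of its boundary. This gives a generically immersed sphere which meets $\Sigma$ once transversely, and which can be chosen to avoid the summand. Tube this sphere to the graph in $S^2\times S^2$ of a map $S^2\to S^2$ of degree $m$, which changes its normal Euler number by $2m$. If necessary, tube it also to the exceptional sphere of $\CPb$. We can thus arrange that its normal Euler number is $-1$.

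The sphere now meets $\{\mathrm{pt}\}\times S^2$ exactly once. Remove its double points by tubing into disjoint parallel copies of $\{\mathrm{pt}\}\times S^2$, as in \cite{Norman}. These copies have trivial normal bundle and miss $\Sigma$. The result is a locally flat embedded sphere $E\subset X$ of square $-1$ which meets $\Sigma$ once transversely.

A neighborhood $N$ of $\Sigma\cup E$ is the plumbing of disk bundles with Euler numbers $-4$ and $-1$. Blowing down $E$ shows that $N\cong D\#\CPb$, where $D$ is the disk bundle over $S^2$ with Euler number $-3$. Let $N_0$ be the rational blow-down of $\Sigma$ in $N$. We claim that $N_0\cong D$; compare \cite{Gompf}.

Indeed, $N$ is obtained from $\nu(\Sigma)$ by attaching a $2$--handle along a circle fiber, with framing $-1$. So $N_0$ is obtained from $Q$ by attaching a $(-1)$--framed $2$--handle along a meridian of the conic. This is the complement of a neighborhood of the strict transform of the conic, after blowing up one point on it. That strict transform is a section of square $3$ of the ruled surface $\PP^2\#\CPb$. Its complement is a disk bundle with Euler number $-3$, proving the claim.

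Every orientation-preserving homeomorphism of $\partial D$, a lens space of order three, is isotopic to the identity or to complex conjugation \cite{Bonahon}. So it extends over $D$. Hence $N\cong N_0\#\CPb$ relative to the boundary. Replacing $N$ by $N_0$ turns $X$ into $S\#\CPb$. We obtain a homeomorphism $h\colon X\to X'$ which is a diffeomorphism outside $N$.

Compare the smooth structure of $X$ with the one pulled back by $h$. Their stable difference is a class in $[X,\mathrm{TOP}/\mathrm O]=H^3(X;\Z/2)$. After enlarging $N$ by a collar, the structures agree near the closure of $X\setminus N$. So this class comes from
\[
H^3(N,\partial N;\Z/2)\cong H_1(N;\Z/2)=0.
\]
In dimensions at least five, smooth structures are classified up to isotopy by such stable classes \cite[Essay IV]{KS}. The two product structures on $X\times\PP^k$ are therefore isotopic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

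\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T\subset\PP^N$, $y$, $K$ and $t$ be given by Theorem~\ref{thm:threefold}. Consider sections of $T$ by hypersurfaces of degree $8$. Choose a smooth section $S$ which avoids the singular points of $T$. Choose also a section $S_0$ through $y$ which avoids the other singular points, is smooth away from $y$, and near $y$ is defined by an even function on $\C^3$ with nondegenerate quadratic part. These conditions are decidable. Each defines a nonempty Zariski open subset of a linear system, on which the topological type is constant. So we can find $S$ and $S_0$ over $\overline\Q$, and argue as if they were general.

Let $V$ be the strict transform of $S_0$ in the blow-up of $T$ at $y$. It is smooth, and it meets the exceptional plane in a conic $\Sigma$ with $\Sigma^2=-4$ in $V$. Both linear systems embed $T^{\reg}$, so the Lefschetz theorem gives
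\[
\pi_1(S)=K,\qquad\pi_1(V\setminus\Sigma)=K.
\]
The meridian of $\Sigma$ is the image of a path from a vector in $\C^3$ to its negative, so it represents $t$. Hence $\pi_1(V)=K/\ncl t$.

We may take $S$ close to $S_0$. Then $S$ is obtained from $S_0$ by replacing a cone neighborhood of $y$ with a compact piece of $\{z_1^2+z_2^2+z_3^2=\varepsilon\}/\pm1$. This quotient is the complement of a conic in $\PP^2$. Thus $S$ is the rational blow-down of $\Sigma$.

Next, $V\setminus\Sigma$ contains a copy of $M$. To see this, choose a smooth point $p\in T$, and affine coordinates on $\PP^N$ whose first three members $\xi_1,\xi_2,\xi_3$ are local coordinates on $T$ centered at $p$. Multiply the homogenization of $\xi_1^2+\xi_2^3+\xi_3^7$ by a linear form which vanishes at $y$ but not at $p$. The resulting section of degree $8$ passes through $y$ and has the singularity $x^2+y^3+z^7$ at $p$. Every nearby general section through $y$ contains its Milnor fiber.

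Let $X_w$ be the blow-up of $V$ at one $\overline\Q$--point, and let $X'_w$ be the blow-up of $S$ at two such points. Then $\pi_1(X_w)=K/\ncl t$ and $\pi_1(X'_w)=K$. If $w\neq1$, then (2) follows from Theorem~\ref{thm:threefold}. If $w=1$, then $t=1$, so the meridian of $\Sigma$ is null-homotopic in $V\setminus\Sigma$. In this case (1) follows from Lemma~\ref{lem:blowdown}.
\end{proof}

\begin{remark}
Two natural questions are not answered here. The proof of Lemma~\ref{lem:blowdown} uses Freedman's theorem, so it says nothing about deciding whether two projective \emph{surfaces} are diffeomorphic. Also, all our fundamental groups surject onto the lattice $\Gamma$. The construction therefore does not show that simple connectivity of smooth projective varieties is undecidable.
\end{remark}

\end{document}
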